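\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=22mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ex}{\mathbb E}
\newcommand{\ve}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\step}[2]{\medskip\noindent\underline{Step #1:} #2\par\smallskip\noindent}

\title{Large energy Ginzburg-Landau minimizers in $\R^N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a minimizer of the complex Ginzburg-Landau energy in
$B_R\subset\R^N$ has energy at most $CR^{N-2}\ln^2R$ in $B_{R/2}$, whatever
its boundary values, and that this bound is sharp. We then describe the
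interior limits of minimizers in all the energy regimes that the bound allows.
It follows, with no assumption on the energy, that every nonconstant local
minimizer in $\R^N$ blows down to a nonzero minimizing cone. In $\R^4$ this
cone is holomorphic.
\end{abstract}

\section{Introduction and main results}

We study complex-valued solutions of
\begin{equation}\label{GL}
 -\Delta u=(1-|u|^2)u
\end{equation}
in $\R^N$, $N\ge3$. The associated energy is $E=E_1$, where
\[
 E_\ve(u;A)=\int_A e_\ve(u),\qquad
 e_\ve(u)=\frac12|\nabla u|^2+\frac1{4\ve^2}(1-|u|^2)^2 .
\]
We call $u$ a minimizer in an open set $\Omega$ if it minimizes the energy for
its own boundary values on each ball $B\Subset\Omega$. When $\Omega=\R^N$ and
$\ve=1$ we speak of a local minimizer.

For real-valued $u$, the classification of local minimizers rests on two
general facts. The energy in $B_R$ is at most $CR^{N-1}$, and the blow-downs
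of $u$ are area-minimizing cones (Modica \cite{Mo}). Savin's theorem
\cite{Sav} starts from there.

For complex-valued $u$ the planar problem was solved by Sandier \cite{Sa} and
Mironescu \cite{Mi}. Sandier and Shafrir \cite{SSh} conjectured that in $\R^3$
the only nonconstant local minimizer is the straight vortex, whose energy in
$B_R$ grows like $2\pi R\ln R$, and they proved that slower growth forces $u$
to be constant. Pigati and Stern \cite{PS} extended this sharp lower bound to
all solutions and all dimensions. Upper bounds are a separate matter. The
elementary comparison argument still gives only $CR^{N-1}$, whereas the
asymptotic theory relating vortices to minimal surfaces
\cite{LR,BBO,ABO,PS,CFW} begins with the \emph{assumption}
$E_\ve\le C|\ln\ve|$, that is, $E(u;B_R)\le CR^{N-2}\ln R$. It therefore says
nothing about a general local minimizer. Our aim is to prove counterparts of
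the two scalar facts in every dimension, without any such assumption.

Let $ju=u^1du^2-u^2du^1$ be the current of $u$, and $dju$ its vorticity. A
closed $2$-form $\omega$ with measure coefficients is dual to an
$(N-2)$-dimensional cycle, whose mass measure we denote by $\|\omega\|$ (see
Section~\ref{sec:not}). For a $1$-form $v\in L^2_{\rm loc}$ such that $dv$ is
a measure, set
\[
 F(v;A)=\frac12\|dv\|(A)+\frac12\int_A|v|^2 .
\]
We distinguish three types of minimizing vorticities $\omega$ in $\Omega$. In
each case the perturbations are compactly supported in a ball
$B\Subset\Omega$.
\begin{itemize}
\item[(I)] $\omega/2\pi$ is an integer multiplicity cycle, and minimizes mass
 among such cycles.
\item[(II)] $\omega$ minimizes mass among cycles with real coefficients.
\item[(III)] $\omega=dv$, and $v$ minimizes $F$.
\end{itemize}

\begin{theorem}\label{th:entire}
Let $u:\R^N\to\C$, $N\ge3$, be a nonconstant local minimizer, and let
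$\Phi(R)=R^{2-N}E(u;B_R)$.
\begin{itemize}
\item[(i)] $\Phi(R)\le C_N\ln^2R$ for $R\ge2$. If $N\le4$, then
 $\Phi(R)=o(\ln^2R)$ as $R\to\infty$.
\item[(ii)] There is a set of radii of logarithmic density one with the
 following property. Every sequence $R_k\to\infty$ in this set has a
 subsequence along which the maps $u_k(x)=u(R_kx)$ satisfy
 $dju_k/n_k\to\omega$ in the sense of distributions, for some numbers
 $n_k\asymp\Phi(R_k)/\ln R_k$. The limit $\omega$ is nonzero and invariant
 under dilations. It is of type (I) if $n_k\asymp1$, of type (II) if
 $1\ll n_k\ll\ln R_k$, and of type (III) if $n_k\asymp\ln R_k$.
\item[(iii)] If $N=4$, every such $\omega$ is a positive superposition of
 planes through the origin, all complex for the same orthogonal complex
 structure.
\end{itemize}
\end{theorem}

Farina \cite{F} proved for $N=3,4$ that a local minimizer with $|u|\to1$ at
infinity is constant. Theorem~\ref{th:entire} removes the restriction on the
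dimension and weakens the hypothesis.

\begin{corollary}\label{cor}
For every $N\ge3$, a local minimizer $u:\R^N\to\C$ with bounded zero set is
constant.
\end{corollary}

Theorem~\ref{th:entire} falls short of the bound $\Phi(R)\le C\ln R$, and it
does not classify local minimizers. We do not decide whether a cone of type
(II), or of type (III) when $N\ge5$, can really arise from one of them. The
theorem follows from two local results, in which nothing is assumed about
boundary values.

\begin{theorem}\label{th:bound}
If $0<\ve\le1/2$ and $u$ is a minimizer of $E_\ve$ in $B_1\subset\R^N$, then
\[
 E_\ve(u;B_{1/2})\le C_N|\ln\ve|^2 .
\]
The right-hand side cannot be replaced by $o(|\ln\ve|^2)$.
\end{theorem}

\begin{theorem}\label{th:limit}
Let $u_k$ be minimizers of $E_{\ve_k}$ in $\Omega\subset\R^N$, with
$\ve_k\to0$, and let $L_k=|\ln\ve_k|$. Assume that
$E_{\ve_k}(u_k;K)\le C_Kn_kL_k$ for all compact $K\subset\Omega$, where
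\begin{equation}\label{regimes}
 \text{\rm(I)}\ \ n_k=1,\qquad\text{\rm(II)}\ \ 1\ll n_k\ll L_k,
 \qquad\text{or}\qquad\text{\rm(III)}\ \ n_k=L_k .
\end{equation}
(In case (III) the assumption always holds, by Theorem~\ref{th:bound}.) Then,
along a subsequence,
\[
 \frac{dju_k}{n_k}\to\omega,\qquad
 \frac{ju_k}{\sqrt{n_kL_k}}\rightharpoonup v,\qquad
 \frac{e_{\ve_k}(u_k)}{n_kL_k}\,dx\rightharpoonup
 \frac12\|\omega\|+\frac12|v|^2dx,
\]
in the sense of distributions, weakly in $L^2_{\rm loc}$, and as measures,
respectively. The vorticity $\omega$ is of the corresponding type. In cases (I)
and (II), $dv=d^*v=0$. In case (III), $\omega=dv$, $v$ minimizes $F$, and
$v\in H^1_{\rm loc}$.

Conversely, on any ball $B\Subset\Omega$, each minimizer of $F$ in $\Omega$ is
the weak limit of $ju_k/L_k$ for some minimizers $u_k$ in $B$.
\end{theorem}

In case (III) the vorticity is thus an $L^2_{\rm loc}$ function. When the
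number of vortices is of order $|\ln\ve|$, they cannot concentrate in the
interior on a filament or on a sheet.

Case (I) is essentially known \cite{LR,ABO}, and is included for completeness.
The functional $F$ was obtained as a $\Gamma$-limit by Jerrard and Soner
\cite{JS2} in dimension two, and by Baldo, Jerrard, Orlandi and Soner
\cite{BJOS} in dimension three. The lower bound that we need follows from the
product estimate of Sandier and Serfaty \cite{SSe}. For the upper bound in
arbitrary dimension, where the vorticity need not be a simple $2$-form, we use
the phase of a Gaussian random superposition of coherent states. This is
suggested by the study of random holomorphic sections \cite{SZ}.

As in \cite{SSh}, minimality is exploited through a comparison map. It is
provided by the following proposition (see Section~\ref{sec:not} for the
notation).

\begin{proposition}\label{prop}
Let $1<p\le2$, $K\ge1$ and $0<\ve\le1/8$. Let $u\in H^1(S_1;\C)$, and let
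$w\in H^1(B_1;\C)$ have its trace in $H^1(S_1)$. Assume that $|u|\le K$,
$|w|\le1$ and
\[
 \mathcal E:=E^{(T)}_\ve(u;S_1)+E^{(T)}_\ve(w;S_1)\le K\ve^{-2}.
\]
Then there is $z\in H^1(B_1;\C)$, equal to $u$ on $S_1$, such that
\[
 E_\ve(z;B_1)^{1/2}\le E_\ve(w;B_1)^{1/2}
 +C\Big(1+|\ln\ve|\big(\|j_Tu-j_Tw\|_{L^p(S_1)}
 +\ve^{\frac2p-1}\mathcal E^{\frac1p}\big)\Big)^{1/2},
\]
where $C=C(N,p,K)$.
\end{proposition}

The proof applies the projection trick of Hardt, Kinderlehrer and Lin
\cite{HKL} to the quotient of $u$ by $w$. For $S^1$-valued boundary data the
trick was used for this energy in \cite{BBM}. What matters here is that the
error is \emph{linear} in the difference of the currents.

\section{Notation and some preliminary results}\label{sec:not}

We write $B_r$ and $S_r$ for the ball and the sphere of radius $r$ centered at
$0$. On a sphere, $\nabla_Tu$ and $j_Tu$ are the tangential parts of
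$\nabla u$ and $ju$, and $E^{(T)}_\ve$ is the energy computed with $\nabla_T$.

Each $2$-covector can be written
$\omega=\sum_i\lambda_i\,e_{2i-1}^*\wedge e_{2i}^*$ in some orthonormal basis,
with $\lambda_i\ge0$. Its mass norm is
\begin{equation}\label{mass}
 \|\omega\|=\sum_i\lambda_i=\max\sum_i|\omega(f_{2i-1},f_{2i})|,
\end{equation}
the maximum being over orthonormal bases $(f_i)$. For a $2$-form with measure
coefficients, $\|\omega\|$ is the total variation with respect to this norm.

Whenever a sequence $\ve_k\to0$ is given, $n_k$ is in one of the regimes
\eqref{regimes}. We write $\ve,L,n$ for $\ve_k,L_k,n_k$, and we set
$\lambda=\lim n/L$. Thus $\lambda=0$ in regimes (I) and (II), and $\lambda=1$
in regime (III). Terms multiplied by $\lambda=0$ are omitted. Outside
Section~\ref{sec:prop}, $p$ is a fixed exponent in $(1,\frac N{N-1})$ unless
we say otherwise.

The first lemma collects known facts; see \cite{BBO} and \cite[Section 2]{SSh}.

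\begin{lemma}\label{lem:known}
Let $u$ solve \eqref{GL} in $B_R$, and let $\Phi(r)=r^{2-N}E(u;B_r)$.
\begin{itemize}
\item[(a)] We have $d^*ju=0$, and $|u|+|\nabla u|\le K_N$ at distance at least
 $1$ from $S_R$. Entire solutions satisfy $|u|\le1$.
\item[(b)] $\Phi'(r)=r^{2-N}\int_{S_r}|\partial_ru|^2
 +\frac12r^{1-N}\int_{B_r}(1-|u|^2)^2$.
\item[(c)] For each $\sigma>0$ there are $\eta,R_0>0$ such that
 $|u(0)|\ge1-\sigma$ whenever $R\ge R_0$ and $\Phi(R)\le\eta\ln R$.
\end{itemize}
\end{lemma}

The second is the product estimate \cite[Theorem 1]{SSe}. Its statement on
integer multiplicity is due to \cite{JS1,ABO}.

\begin{lemma}\label{lem:product}
Let $E_\ve(u_k;K)\le C_KnL$ for all compact $K\subset\Omega$. Along a
subsequence, $dju_k/n$ converges locally in $(C^{0,\gamma}_c)'$, for every
$\gamma\in(0,1]$, to a closed $2$-form $\omega$ with measure coefficients. If
$n=1$, then $\omega/2\pi$ is an integer multiplicity cycle. For continuous
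compactly supported vector fields $X,Y$,
\begin{equation}\label{product}
 \liminf_{k\to\infty}\frac{\|X\cdot\nabla u_k\|_{L^2}\,
 \|Y\cdot\nabla u_k\|_{L^2}}{nL}\ge\frac12\Big|\int\omega(X,Y)\Big| .
\end{equation}
\end{lemma}

Since $p'>N$, the space $W^{1,p'}$ embeds compactly into some $C^{0,\gamma}$.
Hence the convergence also holds strongly in $W^{-1,p}_{\rm loc}$.

\begin{lemma}\label{lem:lower}
In Lemma~\ref{lem:product} assume that the $u_k$ are locally uniformly
bounded, that $ju_k/\sqrt{nL}\rightharpoonup v$, and that
$e_\ve(u_k)\,dx/(nL)\rightharpoonup\mu$. Then $dv=\sqrt\lambda\,\omega$ and
\[
 \mu\ge\tfrac12\|\omega\|+\tfrac12|v|^2dx .
\]
\end{lemma}

\begin{proof}
The first assertion is clear. Fix an orthonormal basis $(f_i)$. Apply
\eqref{product} with $X=\chi f_{2i-1}$ and $Y=\pm\chi f_{2i}$, use
$st\le\frac12(s^2+t^2)$, and sum over $i$. As $\chi\in C_c$ is arbitrary, we
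get $2\mu\ge\sum_i|\omega(f_{2i-1},f_{2i})|$ as measures. Using a countable
dense set of bases and \eqref{mass}, we obtain $2\mu\ge\|\omega\|$.

Now apply this to $u_ke^{-i\sqrt{nL}\,c\cdot x}$, with $c\in\R^N$. Since
$\|1-|u_k|^2\|_{L^2(K)}\le C\ve L$, the limiting vorticity is still $\omega$,
and the limiting energy is $\mu-(c\cdot v-\frac12|c|^2)dx$. So the nonnegative
measure $\mu-\frac12\|\omega\|$ dominates $(c\cdot v-\frac12|c|^2)dx$ for all
$c\in\mathbb Q^N$, and therefore it dominates $\frac12|v|^2dx$.
\end{proof}

\begin{lemma}\label{lem:hodge}
Let $\beta_k$ be $1$-forms on a ball $B^+$ with $d^*\beta_k=0$,
$\|\beta_k\|^2_{L^2}\le CnL$, and $d\beta_k/n\to\omega$ in
$W^{-1,p}_{\rm loc}$. On any smaller concentric ball $B$ we have, along a
subsequence,
\[
 \beta_k=n\,a_k+\sqrt{nL}\,d\varphi_k,\qquad
 a_k\to a\ \text{ in }L^p(B),\qquad
 \varphi_k\to\varphi\ \text{ in }C^1(\overline B),\qquad da=\omega .
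\]
\end{lemma}

\begin{proof}
Let the center be $0$, and let $\zeta\in C_c^\infty(B^+)$ equal $1$ near
$\overline B$. With $\Gamma$ the Newtonian kernel, the forms
$a_k'=d^*\big(\Gamma*(\zeta\,d\beta_k/n)\big)$ converge in $L^p_{\rm loc}$.
The components of $h_k=\beta_k-na_k'$ are harmonic near $\overline B$. There
$h_k/\sqrt{nL}$ is bounded in $L^p$, because $n\le L$, and $dh_k/n$ converges
in the sense of distributions. Both sequences therefore converge smoothly on
$\overline B$, along a subsequence. The Poincar\'e formula
\begin{equation}\label{poincare}
 h=d\Big(\int_0^1h(tx)\cdot x\,dt\Big)+\int_0^1t\,dh(tx)(x,\cdot)\,dt,
\end{equation}
applied to $h_k$, gives the decomposition.
\end{proof}

The last lemma is the upper bound that matches Lemma~\ref{lem:lower}. It is
proved in the Appendix.

\begin{lemma}\label{lem:upper}
Let $B$ be a ball, and let $b\in L^p$ be a $1$-form defined near
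$\overline B$ such that $db$ is a measure. In regime (I) assume that
$db/2\pi$ is an integer multiplicity cycle, and in regime (III) that
$b\in L^2$. Then there are $w_k\in H^1(B;\C)$ with $|w_k|\le1$ such that
$jw_k/n\to b$ in $L^p(B)$ and
\[
 \limsup_{k\to\infty}\frac{E_\ve(w_k;B)}{nL}
 \le\frac12\|db\|(\overline B)+\frac\lambda2\int_B|b|^2 .
\]
In regime (I) this holds along a subsequence.
\end{lemma}

\section{Proof of Proposition~\ref{prop}}\label{sec:prop}

Let $L=|\ln\ve|$ and
$\mathcal A=\|j_Tu-j_Tw\|_{L^p(S_1)}+\ve^{2/p-1}\mathcal E^{1/p}$. Since
$\ve^2\mathcal E\le K$, we have $\ve\mathcal E\le C\mathcal A$.

\step1{The quotient on the sphere.}
On $S_1$ set
\[
 g_0=u\bar w,\qquad g=\frac{g_0}{\max(|g_0|,1/2)},\qquad
 m=\big|1-|u|^2\big|+\big|1-|w|^2\big|,\qquad
 D=|\nabla_Tu|+|\nabla_Tw| .
\]
Then $|g|\le1$, $|g-g_0|+(1-|g|)\le Cm$ and $|\nabla_Tg|\le CD$. Where
$|g_0|>1/2$ we have $|\nabla_Tg|=|j_Tg_0|/|g_0|^2$, with
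$j_Tg_0=|w|^2j_Tu-|u|^2j_Tw$. Elsewhere $m$ is bounded below by a positive
constant. Hence
\[
 |\nabla_Tg|\le4|j_Tu-j_Tw|+CmD .
\]
Let $1/q=1/p-1/2$. As $m\le C$ and $\int m^2\le C\ve^2\mathcal E$, we have
$\|m\|_{L^q}\le C(\ve^2\mathcal E)^{1/q}$. H\"older's inequality gives
\begin{equation}\label{gradg}
 \|\nabla_Tg\|_{L^p(S_1)}\le C\mathcal A .
\end{equation}

\step2{The harmonic extension.}
Let $H$ be the harmonic extension of $g$ to $B_1$, so that $|H|\le1$. Let
$\delta(t)$ be the mean of $|g(x)-g(y)|^2$ over pairs of points of $S_1$ at
geodesic distance $t$. We integrate $\nabla_Tg$ along geodesics and use
$|g|\le1$ and \eqref{gradg}. This gives
$\delta(t)\le C\min\{1,(t\mathcal A)^p\}$. By the trace theorem, and because
$p>1$,
\begin{equation}\label{H}
 \int_{B_1}|\nabla H|^2
 \le C\iint_{S_1\times S_1}\frac{|g(x)-g(y)|^2}{|x-y|^N}
 \le C\int_0^\infty\frac{\min\{1,(t\mathcal A)^p\}}{t^2}\,dt
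 \le C\mathcal A .
\end{equation}

\step3{Projection from a well chosen center.}
For $|c|\le1/2$ and $y\ne c$, let $P_c(y)$ be the point where the ray from $c$
through $y$ meets the unit circle. Set
$\Pi_c(y)=\min\{1,|y-c|/\ve\}\,P_c(y)$. For $|y|\le1$,
\[
 |\Pi_c(y)|\le1,\qquad
 |\nabla\Pi_c(y)|\le\frac C{\max(|y-c|,\ve)},\qquad
 |\Pi_c(y)-y|\le C(1-|y|),
\]
and $|\Pi_c(y)|=1$ unless $|y-c|<\ve$. The averages over $c$ of
$|\nabla\Pi_c(y)|^2$ and of $\ve^{-2}(1-|\Pi_c(y)|^2)^2$ are thus at most $CL$
and $C$, respectively. By Fubini's theorem and \eqref{H} there is a $c$ for
which $G=\Pi_c(H)$ satisfies
\begin{equation}\label{G}
 E_\ve(G;B_1)+\ve\int_{S_1}|\nabla_TG|^2
 \le C(1+L\mathcal A+\ve L\mathcal E)\le C(1+L\mathcal A).
\end{equation}

\step4{Matching the boundary values.}
Let $z_0=wG$. Since $|w|,|G|\le1$, we have
$|\nabla z_0|\le|\nabla w|+|\nabla G|$ and
$1-|z_0|^2\le(1-|w|^2)+(1-|G|^2)$. By Minkowski's inequality,
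\begin{equation}\label{mink}
 E_\ve(z_0;B_1)^{1/2}\le E_\ve(w;B_1)^{1/2}+E_\ve(G;B_1)^{1/2}.
\end{equation}
On $S_1$,
\[
 |z_0-u|=\big|w\,(\Pi_c(g)-g_0)+u\,(|w|^2-1)\big|\le Cm .
\]
Define $z(x)=z_0(x/(1-\ve))$ in $B_{1-\ve}$, which does not increase the
energy. In the remaining layer, interpolate linearly in $|x|$ between
$z_0(x/|x|)$ and $u(x/|x|)$. There $|\partial_rz|\le Cm/\ve$ and
$|1-|z|^2|\le Cm$. The energy of the layer is therefore at most
$C\ve\big(\mathcal E+\int_{S_1}|\nabla_TG|^2\big)$, and the proposition
follows from \eqref{G} and \eqref{mink}.\qed

\medskip
By scaling, the proposition holds on spheres whose radius lies in a fixed
compact subinterval of $(0,\infty)$, provided $\ve$ is small.

\section{Proof of the main results}

\begin{proof}[Proof of the estimate in Theorem~\ref{th:bound}]
For $\ve\ge1/16$ the estimate follows from Lemma~\ref{lem:known}(a). Otherwise
let $L=|\ln\ve|$ and $f(r)=E_\ve(u;B_r)$ for $r\in[1/2,3/4]$. By the same
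lemma, $|u|\le K_N$ in $B_{3/4}$ and
$E^{(T)}_\ve(u;S_r)\le f'(r)\le C\ve^{-2}$. We apply Proposition~\ref{prop} on
$B_r$ with $w=1$ and $p=2$. By minimality,
\[
 f(r)\le C_1L\big(1+\sqrt{f'(r)}\big).
\]
If $f(1/2)>2C_1L$, then $f'\ge f^2/(2C_1L)^2$ on $[1/2,3/4]$. Integrating
$(1/f)'$ over this interval gives $f(1/2)\le16C_1^2L^2$.
\end{proof}

The next lemma compares a minimizer with an average of its translates.
Cutting off a translation in two opposite directions is a familiar device for
scalar minimizers, see \cite{SV}. Here convexity takes the place of the
maximum principle.

\begin{lemma}\label{lem:transl}
Let $\omega$ be of type (II) or (III) in $\Omega$. Put $\lambda=0$ and
$\nu=\|\omega\|$ in the first case, and $\lambda=1$ and
$\nu=\|\omega\|+|v|^2dx$ in the second. Let $\rho$ be an even probability
measure on $\overline B_\kappa$. Let $\eta$ be smooth and compactly supported
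in a ball $B\Subset\Omega$, with $\kappa|\nabla\eta|\le1/2$ and $\eta=1$ on
$U+\overline B_\kappa$ for some open set $U$. Then
\begin{equation}\label{transl}
 \big(\rho*\|\omega\|-\|\rho*\omega\|\big)(U)
 +\lambda\int_U\big(\rho*|v|^2-|\rho*v|^2\big)
 \le C_N\kappa^2\int|\nabla\eta|^2d\nu .
\end{equation}
\end{lemma}

\begin{proof}
For $|h|\le\kappa$ the map $x\mapsto x+\eta(x)h$ is a diffeomorphism of $B$.
Let $\omega_h$ and $v_h$ be the pull-backs of $\omega$ and $v$ by its inverse.
With $A=I+h\otimes\nabla\eta$ and $\omega=\hat\omega\,\|\omega\|$,
\[
 \|\omega_h\|(B)=\int_B\det A\,\big\|(A^{-1})^*\hat\omega\big\|\,d\|\omega\|,
 \qquad
 \int_B|v_h|^2=\int_B\det A\,\big|(A^{-1})^*v\big|^2 .
\]
At each point, $\hat\omega$ is a convex combination of simple unit
$2$-covectors $\omega_i$. The function
$A\mapsto\det A\,\|(A^{-1})^*\omega_i\|$ is smooth on the matrices under
consideration, because the mass of a simple covector is its Euclidean norm.
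When we average over $h$, the first order terms cancel. So if
$\mathcal F(h)=\|\omega_h\|(B)+\lambda\int_B|v_h|^2$, then
\[
 \int\mathcal F(h)\,d\rho(h)\le\mathcal F(0)+C\kappa^2\int|\nabla\eta|^2d\nu .
\]
The averages $\bar\omega=\int\omega_h\,d\rho$ and $\bar v=\int v_h\,d\rho$ are
admissible competitors, so
$\mathcal F(0)\le\|\bar\omega\|(B)+\lambda\int_B|\bar v|^2$. Hence the measure
\[
 \int\|\omega_h\|\,d\rho-\|\bar\omega\|
 +\lambda\Big(\int|v_h|^2d\rho-|\bar v|^2\Big)dx,
\]
which is nonnegative by convexity, has mass at most
$C\kappa^2\int|\nabla\eta|^2d\nu$ in $B$. On $U$ the forms $\omega_h$ and
$v_h$ are the translates of $\omega$ and $v$ by $h$, and \eqref{transl}
follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:limit}]
By Lemma~\ref{lem:known}(a) the $u_k$ are locally uniformly bounded. We
extract a subsequence for which $\omega$, $v$ and $\mu$ exist as in
Lemma~\ref{lem:lower}. Then $d^*v=0$ and $dv=\sqrt\lambda\,\omega$.

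\step1{The comparison inequality.}
Let $B_r\Subset\Omega$, where we take the center to be $0$. Let
$\beta\in L^p$ be a $1$-form with compact support in $B_r$ such that $d\beta$
is a measure. In case (I) assume that $d\beta/2\pi$ has integer multiplicity,
and in case (III) that $\beta\in L^2$. We claim that
\begin{equation}\label{comp}
 \mu(B_r)\le\frac12\|\omega+d\beta\|(\overline B_r)
 +\frac12\int_{B_r}|v+\sqrt\lambda\,\beta|^2 .
\end{equation}
Fix $s>r$ with $B_s\Subset\Omega$. By Lemma~\ref{lem:hodge},
$ju_k=na_k+\sqrt{nL}\,d\varphi_k$ near $\overline B_s$, and so
$v=\sqrt\lambda\,a+d\varphi$. Let $w_k$ be given by Lemma~\ref{lem:upper} on
$B_s$ for $b=a+\beta$, and set $W_k=w_ke^{i\sqrt{nL}\,\varphi_k}$. We have
\[
 e_\ve(W_k)=e_\ve(w_k)+\sqrt{nL}\,jw_k\cdot d\varphi_k
 +\tfrac12nL\,|w_k|^2|d\varphi_k|^2,
\]
and therefore
\begin{equation}\label{Wk}
 \limsup_{k\to\infty}\frac{E_\ve(W_k;B_s)}{nL}
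 \le\frac12\|\omega+d\beta\|(\overline B_s)
 +\frac12\int_{B_s}|v+\sqrt\lambda\,\beta|^2 .
\end{equation}
Since $b=a$ outside $B_r$,
\[
 ju_k-jW_k=(na_k-jw_k)+\sqrt{nL}\,(1-|w_k|^2)\,d\varphi_k=o(n)
 \quad\text{in }L^p(B_s\setminus B_r).
\]
By Fubini's theorem there is $r_k\in(r,s)$ such that, on $S_{r_k}$, the
energies of $u_k$ and $W_k$ are $O(nL)$ and $\|ju_k-jW_k\|_{L^p}=o(n)$. We
apply Proposition~\ref{prop} on $B_{r_k}$. As $p<2$, the quantity in its last
parenthesis is $o(nL)$. The minimality of $u_k$ now gives
\[
 E_\ve(u_k;B_r)\le E_\ve(u_k;B_{r_k})\le E_\ve(W_k;B_s)+o(nL).
\]
Using \eqref{Wk} and letting $s\downarrow r$, we obtain \eqref{comp}.

\step2{Convergence of the energy, and minimality.}
All but countably many radii satisfy $\mu(S_r)=0$. For these, \eqref{comp}
with $\beta=0$ and Lemma~\ref{lem:lower} show that
$\mu=\frac12\|\omega\|+\frac12|v|^2dx$ on $B_r$. Inserting this in
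\eqref{comp} proves that $v$ minimizes $F$ in case (III).

In cases (I) and (II) we get $\|\omega\|(B_r)\le\|\omega+d\beta\|(B_r)$. It
remains to see that each closed measure-valued $2$-form $\sigma$ with compact
support in $B_r$ can be written as $d\beta$. The form
$\beta_0=d^*(\Gamma*\sigma)$ is in $L^p_{\rm loc}$ and satisfies
$d\beta_0=\sigma$. Outside a smaller ball it is smooth and closed, hence equal
to some $d\chi$, because $N\ge3$. Take $\beta=\beta_0-d(\zeta\chi)$, where
$\zeta$ vanishes near the smaller ball and equals $1$ outside a compact subset
of $B_r$.

\step3{Regularity in case (III).}
Apply Lemma~\ref{lem:transl} with $\rho=\frac12(\delta_h+\delta_{-h})$ and
$\kappa=|h|$. It gives
$\int_U|v(x+h)-v(x-h)|^2dx\le C|h|^2\int|\nabla\eta|^2d\nu$. Hence
$v\in H^1_{\rm loc}$ and, whenever $\eta=1$ near $\overline U$,
\begin{equation}\label{H1}
 \int_U|\nabla v|^2\le C_N\int|\nabla\eta|^2d\nu .
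\end{equation}

\step4{The converse.}
Let $v$ minimize $F$, and let $B\Subset B^+\Subset\Omega$ be balls with
$\|dv\|(\partial B^+)=0$. Take $w_k$ from Lemma~\ref{lem:upper} on $B^+$, with
$b=v$ and $n=L$. Let $u_k$ equal $w_k$ outside $B$ and minimize $E_\ve$ in
$B$, so that $|u_k|\le1$. Any weak limit $v'$ of $ju_k/L$ equals $v$ outside
$B$. By Lemma~\ref{lem:lower},
\[
 F(v';B^+)\le\limsup_{k\to\infty}L^{-2}E_\ve(w_k;B^+)\le F(v;B^+).
\]
Since $F$ is strictly convex and $v$ is a minimizer, $v'=v$.
\end{proof}

\begin{proof}[Proof of the sharpness in Theorem~\ref{th:bound}]
Let $v=\frac14dx_1$. If $\beta$ has compact support in $B_2$, then
\[
 \Big|\int v\cdot\beta\Big|
 =\frac14\Big|\int x_2\,(\partial_1\beta_2-\partial_2\beta_1)\Big|
 \le\frac12\|d\beta\|(B_2).
\]
So $v$ minimizes $F$ in $B_2$. The converse part of Theorem~\ref{th:limit}
provides minimizers $u_k$ in $B_1$ with $|u_k|\le1$ and
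$ju_k/L\rightharpoonup v$. They satisfy
$\liminf L^{-2}E_\ve(u_k;B_{1/2})\ge|B_{1/2}|/32$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:entire}]
Given $R_k\to\infty$, the map $u_k(x)=u(R_kx)$ is a minimizer of $E_\ve$ in
$\R^N$ for $\ve=1/R_k$, and
\begin{equation}\label{scale}
 E_\ve(u_k;B_r)=r^{N-2}\Phi(rR_k).
\end{equation}
We shall use smooth functions $\eta_T$ equal to $1$ in $B_T$, vanishing outside
$B_{T^2}$, and satisfying $|\nabla\eta_T|\le C/(|x|\ln T)$. If $\nu$ is a
measure with $\nu(B_r)\le Cr^2$ for $r\ge1$, a dyadic decomposition gives
\begin{equation}\label{parab}
 \int|\nabla\eta_T|^2d\nu\le\frac C{\ln T}\to0\quad\text{as }T\to\infty .
\end{equation}

\step1{Proof of (i).}
The first bound is Theorem~\ref{th:bound}, rescaled. Let $N\le4$, let
$R_k\to\infty$ be arbitrary, and apply Theorem~\ref{th:limit} with $n=L$. The
limit $v$ minimizes $F$ in $\R^N$, and $F(v;B_r)\le Cr^{N-2}$ by
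\eqref{scale}. From \eqref{H1} and \eqref{parab} we see that $v$ is constant,
and the growth bound then forces $v=0$. The convergence of the energy gives
$\Phi(R_k)/\ln^2R_k\to0$ along a subsequence. This proves (i).

\step2{Choice of the radii.}
If $|u|\equiv1$, then $u$ is harmonic and bounded, hence constant. So
$|u(x_0)|<1$ at some point, and Lemma~\ref{lem:known}(c), applied at $x_0$,
gives $\Phi(R)\ge c\ln R$ for large $R$. The function $\ell(t)=\ln\Phi(e^t)$
is nondecreasing, and $0\le\ell(t)\le2\ln t+C$ for large $t$. We keep the
radii $R=e^t$ for which
\begin{equation}\label{good}
 \ell(t+t^{1/3})-\ell(t-t^{1/3})\le t^{-1/3}.
\end{equation}
The integral of the left-hand side over $[T,2T]$ is at most $CT^{1/3}\ln T$.
The discarded $t\in[T,2T]$ therefore have measure at most
$CT^{2/3}\ln T=o(T)$, so the remaining radii have logarithmic density one.

\step3{Proof of (ii).}
Let $R_k\to\infty$ satisfy \eqref{good}. Then $\Phi(rR_k)/\Phi(R_k)\to1$ for
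each $r>0$. The ratio $\Phi(R_k)/L$ lies in $[c,CL]$. Passing to a
subsequence, we may choose $n$ in one of the regimes \eqref{regimes} so that
$\Phi(R_k)/(nL)\to\theta\in(0,\infty)$. Theorem~\ref{th:limit} applies. By
\eqref{scale}, its limits satisfy
\begin{equation}\label{dens}
 \frac12\|\omega\|(B_r)+\frac12\int_{B_r}|v|^2=\theta r^{N-2}
 \quad\text{for all }r>0 .
\end{equation}
If $\omega=0$, then $dv=d^*v=0$ and $v$ is harmonic. The mean value inequality
and \eqref{dens} then give $v=0$, contradicting $\theta>0$. Thus $\omega\ne0$.

By Lemma~\ref{lem:known}(b), for every $r>1$,
\[
 \int_{B_r\setminus B_{1/r}}|x|^{2-N}|\partial_ru_k|^2
 \le\Phi(rR_k)-\Phi(R_k/r)=o(nL).
\]
We use \eqref{product} with $X=\chi(x)x$, where $\chi$ is supported away from
$0$, and we note that $\omega$ has no atom at $0$ by \eqref{dens}. It follows
that $\omega(x,\cdot)=0$. Since $d\omega=0$, Cartan's formula shows that
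$\omega$ is invariant under dilations.

\step4{Proof of (iii).}
By (i), type (III) does not occur when $N=4$. For type (I) the assertion is
Morgan's theorem \cite{Mor}: a two-dimensional area-minimizing integral cone
is a sum of planes that are complex for one orthogonal complex structure on
their span.

Let $\omega$ be of type (II), and let $\rho$ be a smooth even probability
density, positive exactly on $B_\kappa$. By Lemma~\ref{lem:transl} and
\eqref{parab}, the continuous functions $\rho*\|\omega\|$ and
$\|\rho*\omega\|$ are equal. Choose an orthonormal basis that puts the
covector $\rho*\omega(0)$ in the normal form of \eqref{mass}. Then
\[
 \int\rho\,\big(\|\omega\|-\omega(e_1,e_2)-\omega(e_3,e_4)\big)=0,
\]
so $\|\omega\|=\omega(e_1,e_2)+\omega(e_3,e_4)$ on $B_\kappa$. Letting
$\kappa\to\infty$, we find one basis for which this holds on all of $\R^4$.

Let $Je_1=e_2$ and $Je_3=e_4$. By the equality case of Wirtinger's inequality,
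$\omega$ is a positive $(1,1)$-current for $J$. In particular
$\omega(x,\cdot)=0$ implies $\omega(Jx,\cdot)=0$. Being closed, $\omega$ is
then the pull-back of a positive measure under the projection
$\C^2\setminus\{0\}\to\mathbb{CP}^1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Suppose that $u$ is nonconstant, and let $u_k$ and $\omega$ be as in
Theorem~\ref{th:entire}(ii). Let $B$ be a ball with $0\notin\overline B$. For
large $k$, $u_k$ has no zeros in $B$.

Fix a coordinate $2$-plane and write $x=(x',x'')$ accordingly. Consider the
circles $\gamma=\{|x'-y|=t\}\times\{x''\}$, where $y$ is fixed and $(t,x'')$
ranges over a box with $t\ge t_0>0$, chosen so that all the circles lie in
$B$. Let $e_\gamma=\int_\gamma e_\ve(u_k)$. Its integral over the box is
$O(L^2)$.

The one-dimensional Sobolev inequality gives
$\max_\gamma(1-|u_k|^2)^2\le C\ve e_\gamma$. So if $e_\gamma\le\ve^{-1/2}$,
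then $|u_k|\ge1/2$ on $\gamma$. As $u_k$ has degree zero on $\gamma$,
\[
 \Big|\int_\gamma ju_k\Big|
 =\Big|\int_\gamma\frac{|u_k|^2-1}{|u_k|^2}\,ju_k\Big|\le C\ve e_\gamma .
\]
The other circles form a set of measure $O(\ve^{1/2}L^2)$. By the
Cauchy-Schwarz inequality they contribute $O(\ve^{1/4}L^2)$ to the integral of
$|\int_\gamma ju_k|$ over the box. This integral therefore tends to $0$.

By Stokes' theorem, the component of $\omega$ along the chosen plane vanishes
on all test functions $\phi_1(|x'-y|)\phi_2(x'')$ with small support in $B$
and $\phi_1$ constant near $0$. These include mollifiers. Hence $\omega=0$ in
$\R^N\setminus\{0\}$. Since $\omega$ has no atom at $0$, this contradicts
$\omega\ne0$.
\end{proof}

\section*{Appendix. Proof of Lemma~\ref{lem:upper}}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

In Steps 1 and 2 we assume that $n\to\infty$. By mollification and a diagonal
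argument, we may suppose that $b\in C_c^\infty(\R^N)$, and it suffices to
prove the energy bound up to an error $C\delta$, for any $\delta>0$. We write
$D=d-inb$.

\step1{A family of coherent states.}
We claim that for large $n$ there are an integer $m$ and a $C^1$ map
$S:\overline B\to\C^m$ with
\begin{equation}\label{frame}
 |S|=1,\qquad|DS|^2\le n\big(\|db\|+N\delta\big)\quad\text{in }\overline B .
\end{equation}
Let $A(x)$ be the skew-symmetric matrix of $db(x)$, and let
$M=(A^tA+\delta^2I)^{1/2}$. The matrix $M$ is smooth in $x$, and
$\tr M\le2\|db\|+N\delta$. Set
\[
 \psi(x,z)=\det\Big(\frac{nM(x)}{2\pi}\Big)^{1/4}e^{-\frac n4M(x)z\cdot z},
 \qquad
 \phi(x,y)=\int_0^1b\big(y+t(x-y)\big)\cdot(x-y)\,dt .
\]
Then $\psi(x,\cdot)^2$ is the Gaussian probability density with covariance
$(nM(x))^{-1}$. By \eqref{poincare}, with $z=x-y$,
\[
 |d_x\phi-b(x)|\le\tfrac12|A(x)z|+C|z|^2 .
\]
Let $S(x)\in L^2(\R^N;\C)$ be the unit vector
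$y\mapsto\psi(x,x-y)e^{in\phi(x,y)}$. Since $\psi$ is real and
$\|\nabla_x\psi(x,\cdot)\|_{L^2}\le C_\delta$,
\begin{align*}
 |DS|^2&=\int\Big(|\nabla_z\psi+\nabla_x\psi|^2
 +n^2\psi^2|d_x\phi-b|^2\Big)dz\\
 &\le\frac n4\tr M+\frac n4\tr(A^tAM^{-1})+C_\delta\sqrt n
 \le\frac n2\tr M+C_\delta\sqrt n .
\end{align*}
The map $S$ is $C^1$ on the compact set $\overline B$, so its projections onto
increasing finite-dimensional subspaces with dense union converge to it in
$C^1$. Normalizing such a projection gives \eqref{frame}.

\step2{A random superposition.}
Let $\xi_1,\dots,\xi_m$ be independent standard complex Gaussian variables,
and set
\[
 s=\sum_j\xi_jS_j,\qquad w=\frac s{\max(|s|,\ve)} .
\]
Fix $x\in B$. The variable $|s|^2$ has density $e^{-t}$ on $(0,\infty)$. Write
$DS=\alpha S+S^\perp$, where $\alpha$ is a complex covector and the components
of $S^\perp$ are Hermitian-orthogonal to $S$. Then $Ds=\alpha s+Z$, where $Z$
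is a centered, circularly symmetric Gaussian vector independent of $s$, and
$|\alpha|^2+\Ex|Z|^2=|DS|^2$. Moreover,
\[
 Dw=iw\,\im(\alpha+Z/s)\ \text{ if }|s|>\ve,\qquad
 Dw=(\alpha s+Z)/\ve\ \text{ if }|s|<\ve .
\]
The event $|s|<\ve$ has probability at most $\ve^2$. It contributes at most
$|DS|^2$ to $\Ex|Dw|^2$, and at most $1/4$ to the expected potential energy
density. By circular symmetry, the event $|s|>\ve$ contributes to $\Ex|Dw|^2$
at most
\[
 |\alpha|^2+\frac12\,\Ex|Z|^2\int_{\ve^2}^\infty\frac{e^{-t}}t\,dt
 \le(L+1)|DS|^2 .
\]
Also $|Dw|\le|\alpha|+|Z|/|s|$ and $p<2$, so $\Ex|Dw|^p\le Cn^{p/2}$. Now
\[
 |\nabla w|^2\le|Dw|^2+2n|b||Dw|+n^2|b|^2,\qquad
 \big|jw-n|w|^2b\big|\le|Dw| .
\]
With \eqref{frame} we obtain
\begin{gather*}
 \Ex\,E_\ve(w;B)\le\frac{n(L+2)}2\int_B\big(\|db\|+N\delta\big)
 +\frac{n^2}2\int_B|b|^2+Cn^{3/2},\\
 \Ex\,\|jw/n-b\|_{L^p(B)}^p\le C(\ve^2+n^{-p/2}).
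\end{gather*}
Note that $n^{3/2}=o(nL)$, since $n\le L$. Let $w_k$ be a realization for
which
\[
 \frac{E_\ve(w;B)}{nL}+n^{p/4}\|jw/n-b\|^p_{L^p(B)}
\]
does not exceed its expectation. The expectation of the second term tends to
$0$, so $w_k$ has the required properties.

\step3{The regime $n=1$.}
Let $B^+$ be a slightly larger concentric ball. By \cite[Theorem 1.1]{ABO}
there are maps $w_k'$ on $B^+$ with $djw_k'\to db$ and
$E_\ve(w_k';B^+)/L\to\frac12\|db\|(B^+)$. Truncation affects neither the first
limit nor the upper bound on the energy, so we assume $|w_k'|\le1$.

Let $d\psi_k$ be the $L^2(B^+)$-orthogonal projection of $jw_k'$ onto exact
forms. Set $\beta_k=jw_k'-d\psi_k$ and $w_k''=w_k'e^{-i\psi_k}$. Then
$d^*\beta_k=0$ and $E_\ve(w_k'';B^+)\le E_\ve(w_k';B^+)$. By H\"older's
inequality,
\[
 jw_k''-\beta_k=(1-|w_k'|^2)\,d\psi_k\to0\quad\text{in }L^p(B^+).
\]
Lemma~\ref{lem:lower}, applied to $w_k''$, now shows that
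$\beta_k/\sqrt L\rightharpoonup0$ and that the normalized energies converge to
the measure $\frac12\|db\|$. By Lemma~\ref{lem:hodge},
$\beta_k=a_k+\sqrt L\,d\varphi_k$ on $B$, where $a_k\to a$ in $L^p$, $da=db$,
and $d\varphi_k\to0$ uniformly.

The form $b-a$ is exact on $B$. So there are smooth functions $\chi_k$ with
$d\chi_k\to b-a$ in $L^p(B)$ and $\|d\chi_k\|_{L^\infty}=o(\sqrt L)$. The maps
$w_k=w_k''\,e^{i(\chi_k-\sqrt L\varphi_k)}$ satisfy $jw_k\to b$ in $L^p(B)$
and $E_\ve(w_k;B)=E_\ve(w_k'';B)+o(L)$. This completes the proof.\qed

\end{document}
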